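\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\R{\mathbb R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title[The optimal Riemannian gap theorem]{The optimal Riemannian gap theorem and Ricci flow of collapsed regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete $n$-manifolds with non-negative $(n-2)$-Ricci curvature. This class includes non-negative sectional curvature and, for $n\geq4$, the weakly PIC1 condition. We show that such a manifold is flat if the average of its scalar curvature over concentric balls of radius $r$ is $o(r^{-2})$ along some sequence $r\to\infty$. This is the Riemannian analogue of Ni's optimal gap theorem. No volume growth and no pointwise upper curvature bound is assumed. We also prove a stable version with the optimal rate, and a local version: a ball with curvature bounded below and small average scalar curvature can be smoothed by a local Ricci flow for a definite time, however collapsed it is.
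\end{abstract}
\maketitle

\section{Introduction}
Throughout this paper $(M^n,g)$ is a smooth, connected, complete Riemannian manifold without boundary, $n\geq 3$, and $R$ is its scalar curvature. We are interested in the scale invariant quantities
$$k(p,r):=\frac{r^2}{\vol B_r(p)}\int_{B_r(p)}R\,dV,\qquad k_\infty:=\liminf_{r\to\infty}k(p,r).$$
If $\Ric\geq0$, then $k_\infty$ is independent of $p$, by volume comparison.

A gap theorem says that non-negative curvature cannot decay too quickly unless it vanishes. Early results of this kind assume pointwise decay: see Mok--Siu--Yau \cite{MSY} and Greene--Wu \cite{GW}, and later \cite{ESS,Dre,PT}. In \cite{Ni}, L. Ni proved the optimal statement for K\"ahler manifolds: non-negative bisectional curvature and $k(p,r)\to0$ imply flatness. It is enough that $k_\infty=0$; see also \cite{NN}.

The Riemannian analogue has been established only under further hypotheses. Chan and Lee \cite{CL} proved it for weakly PIC1 manifolds of Euclidean volume growth. Without a volume assumption, they obtained flatness when the complex sectional curvature is non-negative and
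\begin{equation}\label{kato}
\sup_{x\in M}\int_0^\infty k(x,r)\,\frac{dr}{r}<\ep(n).
\end{equation}
Deruelle, Lee, Schulze, Simon and Topping \cite[Theorem 1.10]{DLSST} showed that \eqref{kato} also implies flatness for weakly PIC1 manifolds of dimension $n\geq4$ with sectional curvature bounded below. They record the optimal statement as unresolved \cite[Section 1.2]{DLSST}. Our aim is to prove it, under a curvature condition weaker than all of these Riemannian ones.

\begin{notation}
For $\kappa\geq0$, we write $\Ric_{n-2}\geq-\kappa$ if $\sum_{i=1}^{n-2}\sec(e,e_i)\geq-\kappa$ for all orthonormal $e,e_1,\dots,e_{n-2}$. Equivalently,
\begin{equation}\label{cond}
\sec(e,e')\leq\Ric(e,e)+\kappa\quad\text{for all orthonormal }e,e'.
\end{equation}
Summing over $e'$ gives $\Ric\geq-2\kappa$. The Euclidean unit ball has volume $\omega_n$, $\AVR:=\lim_{r\to\infty}\vol B_r(p)/(\omega_nr^n)$, and $\widetilde M$ is the universal cover. For a Ricci flow $\partial_tg=-2\Ric$, the distance and the balls at time $t$ are $d_t$ and ${}^tB_r(x)$.
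\end{notation}

\begin{theorem}\label{gap}
Let $(M^n,g)$ be complete with $\Ric_{n-2}\geq0$.
\begin{itemize}
\item[(a)] If $k_\infty=0$, then $g$ is flat.
\item[(b)] In general, $\AVR(\widetilde M)\geq1-C(n)\,k_\infty$.
\item[(c)] For every $\alpha>0$ there is an $\ep=\ep(n,\alpha)>0$ with the following property. If $k_\infty<\ep$, then $\widetilde M$ is diffeomorphic to $\R^n$, and there is a smooth complete Ricci flow $(M,g(t))_{t\in[0,\infty)}$ with $g(0)=g$ and $|\Rm|\leq\alpha/t$.
\end{itemize}
\end{theorem}

\begin{remark}
The hypothesis holds if $\sec\geq0$. For $n\geq4$ it holds on weakly PIC1 manifolds, since these satisfy $\sec(e,e_1)+\sec(e,e_2)\geq0$ (see \cite[Section 2]{Top}). In particular, in the results above which use \eqref{kato}, it suffices that the integral be finite at one point.
\end{remark}

\begin{remark}
For $n\geq4$ one cannot replace $\Ric_{n-2}\geq0$ by the next condition in the scale, $\Ric\geq0$: consider the product of the Eguchi--Hanson space with $\R^{n-4}$. For $n=3$ our hypothesis is $\sec\geq0$, and we do not treat $\Ric\geq0$ in that dimension. See \cite{CL,CLL} for related three dimensional results.
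\end{remark}

\begin{remark}
A rounded cone $dr^2+a^2r^2g_{S^{n-1}}$ with $a<1$ has $\sec\geq0$, $\AVR=a^{n-1}$ and $k_\infty=n(n-1)(a^{-2}-1)$. So the decay assumption in (a) and the linear rate in (b) are optimal. Smallness in (c) is needed to obtain Euclidean volume growth of $\widetilde M$. Indeed, the quotient of $\mathbb C^2\times\R$ by the $\R$-action $(z,s)\mapsto(e^{it}z,s+t)$ is a metric on $\R^4$ with $\sec\geq0$, $k_\infty<\infty$ and cubic volume growth.
\end{remark}

The flow in (c) comes from the following local theorem.

\begin{theorem}\label{local}
Let $\alpha>0$ and $0<\sigma<1$. There are $\ep,T>0$, depending only on $n,\alpha,\sigma$, with the following property. Let $p\in M$ and $r>0$ satisfy
\begin{itemize}
\item $\Ric_{n-2}\geq-r^{-2}$ on $B_r(p)$, and
\item $\int_{B_r(p)}\max(R,0)\,dV\leq\ep\, r^{-2}\vol B_r(p)$.
\end{itemize}
Then there is a smooth Ricci flow $g(t)$ on $B_{(1-\sigma)r}(p)\times[0,Tr^2]$ with $g(0)=g$ and $|\Rm|\leq\alpha/t$.
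\end{theorem}

\begin{remark}
The model for Theorem \ref{local} is the theorem of M. Simon \cite{Sim}, in which a three dimensional ball with sectional curvature and volume bounded below is smoothed for a definite time. Here there is no assumption on the volume. In return, the estimate concerns the solution we construct, and not every complete solution. This restriction is unavoidable, by an observation of Topping: a thin flat cylinder, capped off at both ends, becomes extinct in an arbitrarily short time. One may take its product with $\R^{n-2}$.
\end{remark}

\section{Comments on the proofs, and the role of Morse theory in them}

The proof of Theorem \ref{local} shares a principle with \cite{Sim}: in the presence of a lower curvature bound, the volume of a single ball should control everything inside it. The Bishop--Gromov theorem passes the volume bound down to all smaller scales. For the flow, one asks for an estimate at time $t$ only at points whose distance from the boundary is a large multiple of $\sqrt t$. After rescaling $t$ to one, such a point is the centre of a very large ball on which the initial curvature is almost non-negative. A rough bound $c_0/t$ can be carried a little further in time, and can then be improved at the centre, provided the volume there persists. We combine this scheme with the restarting construction of Hochard \cite{Hoc} and Simon--Topping \cite{ST2}.

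What we lack is the volume bound, and on $M$ itself it is false. We obtain it on an \emph{unwrapping} of the ball, that is, the space of short paths modulo short homotopies. This construction goes back to Gromov \cite{Gro}; see also \cite{CGT}. Local lifts of Ricci flows are used in \cite{DLSST} as well. There they are produced from a flow which is already known to satisfy $|\Rm|\leq c_0/t$. Here we must produce them with no upper curvature bound.

The volume of an unwrapping is found by counting classes of short paths from $x$ to $y$ and integrating over $y$. Each geodesic of index zero creates a class, and each geodesic of index one destroys at most one. So the volume is at least the integral of the Jacobian of $\exp_x$ over the vectors of index zero, minus its integral over those of index one. Integrating Morse inequalities in this way is an idea of Berger and Bott \cite{BB}.

The main new observation is Lemma \ref{jac}. Under \eqref{cond}, the Jacobian along a geodesic of index one is bounded \emph{linearly} by the integral of the Ricci curvature along it. A linear bound can be averaged with Liouville's theorem, as in the Hopf--Green argument \cite{Gre}, and the average is controlled by $k$. This gives almost Euclidean volume at some point near $p$. The number of classes, unlike the number of geodesics, is stable when the base point moves, so the estimate transfers to $p$.

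Parts (a) and (b) of Theorem \ref{gap} need only this volume estimate and comparison geometry. The flow argument is needed for Theorem \ref{local} and for the flow in part (c).

\section{Some local estimates}

In this section we construct the unwrappings, and then prove the estimate which will be applied to Ricci flows on them.

For $v\in T_xM$ let $\gamma_v(t)=\exp_x(tv)$, $t\in[0,1]$, and $J(v)=|\det(d\exp_x)_v|$. Put $\chi(v)=1$ if the Morse index of $\gamma_v$ is zero, $\chi(v)=-1$ if it is one, and $\chi(v)=0$ otherwise. Where $\Ric_{n-2}\geq-\kappa$, we set
$$q(w):=\Ric(w,w)+2\kappa|w|^2\geq0,\qquad Q(v):=\int_0^1t(1-t)\,q(\gamma_v'(t))\,dt .$$

\begin{lemma}\label{jac}
Assume $\Ric_{n-2}\geq-\kappa$ along $\gamma_v$, and $\kappa|v|^2\leq1$. Then
\begin{equation}\label{signed}
\chi(v)J(v)\geq1-(n-1)Q(v).
\end{equation}
If $\gamma_v$ has index zero, then also $J(v)\leq e^{\kappa|v|^2/3}$.
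\end{lemma}

\begin{proof}
We may assume $v\neq0$. Let $K(t)$ be the Jacobi operator $\Rm(\cdot,\gamma_v')\gamma_v'$, written in a parallel orthonormal frame of the normal bundle. Let $\lambda_i$ be the non-zero eigenvalues, with multiplicity, of the form $\int_0^1\langle KX,X\rangle$ with respect to $\int_0^1|X'|^2$ on $H^1_0([0,1],\R^{n-1})$. The index of $\gamma_v$ is the number of $\lambda_i>1$. By Lemma \ref{product} in the Appendix,
\begin{equation}\label{prod}
J(v)=\prod_i|1-\lambda_i|,\qquad\sum_i\lambda_i=\int_0^1t(1-t)\tr K\,dt=Q-\frac{\kappa|v|^2}{3}.
\end{equation}
Condition \eqref{cond} gives $K\leq q(\gamma_v')I$. This has two consequences:
\begin{equation}\label{two}
\lambda_i\leq Q\ \text{ for every }i,\qquad\sum_{\lambda_i>0}\lambda_i\leq(n-1)Q.
\end{equation}
The first follows from $|X(t)|^2\leq t(1-t)\int_0^1|X'|^2$. For the second, compare $K$ with $q(\gamma_v')I$ by the min-max principle. The eigenvalues of the latter are non-negative, and their sum is $(n-1)Q$ by Lemma \ref{product}.

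If the index is zero, then all $\lambda_i\leq1$, and
$$1-\sum_{\lambda_i>0}\lambda_i\leq\prod_i(1-\lambda_i)\leq\exp\Big(-\sum_i\lambda_i\Big).$$
This proves both claims in this case.

If the index is one, let $\lambda_1$ be the eigenvalue larger than one. For $i\neq1$ we have $0\leq1-\lambda_i\leq e^{-\lambda_i}$. Hence \eqref{prod} and \eqref{two} give
$$J(v)\leq(\lambda_1-1)\exp\Big(\lambda_1-\sum_i\lambda_i\Big)\leq(Q-1)e^{1/3}\leq2(Q-1),$$
and so $-J(v)\geq2-2Q\geq1-(n-1)Q$.

If the index is at least two, then $Q>1$ by \eqref{two}, and the right hand side of \eqref{signed} is negative.
\end{proof}

All paths are piecewise smooth. We write $cc'$ for $c$ followed by $c'$, and $\bar c$ for the reverse of $c$. Two paths are \emph{$h$-homotopic} if they are homotopic, with fixed end points, through paths of length less than $h$. A loop is \emph{$h$-contractible} if it is $h$-homotopic to the constant loop.

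For $0<r\leq h$, let $\beta(x,y,r,h)$ be the number of $h$-homotopy classes of paths from $x$ to $y$ which contain a path of length less than $r$. It is non-increasing in $h$. Let $N_i(x,y,r)$ be the number of geodesics from $x$ to $y$ of index $i$ and length less than $r$. We define
$$W(x,r,h):=\int_M\beta(x,y,r,h)\,dV(y),\qquad V_i(x,r):=\int_MN_i(x,y,r)\,dV(y).$$
By the area formula, $V_i(x,r)$ is the integral of $J$ over the vectors $v\in T_xM$ of index $i$ with $|v|<r$. The measurability of $\beta$ is checked in the next proof.

\begin{lemma}\label{count}
Let $0<r\leq h$.
\begin{itemize}
\item[(i)] $V_0(x,r)-V_1(x,h)\leq W(x,r,h)\leq V_0(x,r)$, and $W(x,r,h)\geq\vol B_r(x)$.
\item[(ii)] If $d(p,x)<s$ and $r+s\leq h$, then $W(p,r+s,h)\geq W(x,r,h+s)$.
\item[(iii)] Suppose some loop at $x$ of length less than $\ell$ is $h$-contractible, but is not $(2r+\ell)$-contractible. Then $2W(x,r,h+r)\leq V_0(x,r+\ell)$.
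\end{itemize}
\end{lemma}

\begin{proof}
We prove the corresponding inequalities for $\beta$, at almost every $y$.

(i) Let $y$ be a regular value of $\exp_x$. Any homotopy can be replaced by one through broken geodesics of constant speed, without increasing lengths. So the $h$-homotopy classes correspond to the components of the space of paths of energy less than $h^2$. By Morse theory \cite[\S16]{Mil}, this space has the homotopy type of a finite complex with one $i$-cell for each geodesic of index $i$ and length less than $h$. The complex has $N_1(x,y,h)$ edges, and each edge joins at most two components. Hence the $N_0(x,y,r)$ vertices of length less than $r$ lie in at least $N_0(x,y,r)-N_1(x,y,h)$ components. Every component contains a vertex, so also
$$\beta(x,y,r,h)\leq\beta(x,y,r,r)\leq N_0(x,y,r).$$
Finally, $\beta(x,y,r,h)\geq1$ for $y\in B_r(x)$.

(ii) Let $b$ be a path from $p$ to $x$ of length less than $s$. Let $c,c'$ be paths from $x$ to $y$ of length less than $r$. If $bc$ and $bc'$ are $h$-homotopic, then $c\simeq\bar bbc\simeq\bar bbc'\simeq c'$ is an $(h+s)$-homotopy. Thus $\beta(p,y,r+s,h)\geq\beta(x,y,r,h+s)$.

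The same argument applies at the other end point. It shows that $\beta(x,\cdot,r,h)$ is constant near each regular value $y$ which is not joined to $x$ by a geodesic of length exactly $r$ or $h$. Almost every $y$ is of this kind, so $\beta$ is measurable.

(iii) This is a version of Anderson's counting argument \cite{And}. Let $\gamma$ be the loop, and note that $h>2r+\ell$. Let $c_1,\dots,c_m$ be paths from $x$ to $y$ of length less than $r$, in distinct $(h+r)$-homotopy classes. Each $\gamma c_i$ is $(h+r)$-homotopic to $c_i$. It is not $(r+\ell)$-homotopic to $c_i$, for otherwise $\gamma\simeq\gamma c_i\bar c_i\simeq c_i\bar c_i$ would be $(2r+\ell)$-contractible. So the $2m$ paths $c_i,\gamma c_i$ lie in distinct $(r+\ell)$-homotopy classes. Now use (i).
\end{proof}

\begin{lemma}\label{average}
Let $0<r,s\leq h$ and $\kappa h^2\leq1$, and assume $\Ric_{n-2}\geq-\kappa$ on $B_{2h}(p)$. Then there is an $x\in B_s(p)$ with
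$$W(x,r,h)\geq\omega_nr^n-C(n)\,(h/s)^n\,h^n\big(k(p,2h)+8n\kappa h^2\big).$$
\end{lemma}

\begin{proof}
Let $x\in B_s(p)$. Apply \eqref{signed} to all $v\in T_xM$ with $|v|<r$. For the vectors of index one with $r\leq|v|<h$, use its consequence $J\leq(n-1)Q$. By Lemma \ref{count}(i),
$$W(x,r,h)\geq\omega_nr^n-(n-1)\int_{\{v\in T_xM:\,|v|<h\}}Q(v)\,dv .$$
The geodesic flow preserves the Liouville measure on $TM$. For $t\in[0,1]$ it maps the vectors of length less than $h$ over $B_s(p)$ to vectors of length less than $h$ over $B_{2h}(p)$. Since $q\geq0$ there,
\begin{align*}
\int_{B_s(p)}\int_{|v|<h}Q\,dv\,dV&\leq\frac16\int_{B_{2h}(p)}\int_{|w|<h}q\,dw\,dV\\
&=\frac{\omega_nh^{n+2}}{6(n+2)}\int_{B_{2h}(p)}(R+2n\kappa)\,dV.
\end{align*}
Choose $x$ at which the inner integral on the left is at most its mean. The claim follows from $\vol B_{2h}(p)\leq C(n)(h/s)^n\vol B_s(p)$.
\end{proof}

A \emph{$\delta$-unwrapping of radius $\rho$} at $p\in M$ is a local isometry $\pi:(N^n,\tilde p)\to(M,p)$ such that
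\begin{itemize}
\item $N=B_\rho(\tilde p)$, and closed balls about $\tilde p$ of radius less than $\rho$ are compact;
\item $\vol N\geq(1-\delta)\omega_n\rho^n$.
\end{itemize}
It need not be a covering map. The first property allows us to apply the Bishop--Gromov theorem at $\tilde p$.

\begin{theorem}\label{unwrap}
For $0<\delta\leq\frac14$ there is an $\ep_1=\ep_1(n,\delta)>0$ with the following property. Assume $\Ric_{n-2}\geq-\ep_1r^{-2}$ on $B_r(p)$, and $k(p,r)\leq\ep_1$. Then there is a $\delta$-unwrapping $\pi$ of radius $\rho=r/(240n)$ at $p$. Moreover, if $s\leq\rho$ and all loops at $p$ of length less than $2s$ are $\frac r{10}$-contractible, then $\pi$ is injective on $B_s(\tilde p)$.
\end{theorem}

\begin{proof}
Scale so that $r=1$, and put $\ell=2\rho=\frac1{120n}$. Let $a\in\{\rho,\frac1{40}\}$ and $0<s_0<\rho$. Lemma \ref{average} with $h=\frac12$, together with Lemma \ref{count}(ii), gives an $x\in B_{s_0}(p)$ with
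$$W(p,a,\tfrac14)\geq W(x,a-s_0,\tfrac12)\geq\omega_n(a-s_0)^n-C(n)s_0^{-n}\ep_1.$$
Choose first $s_0$ and then $\ep_1\leq\frac1{100}$ small. We obtain
\begin{equation}\label{Wlarge}
W(p,a,\tfrac14)\geq(1-\delta)\omega_na^n\quad\text{for }a\in\{\rho,\tfrac1{40}\}.
\end{equation}

We claim:
\begin{equation}\label{nodeath}
\text{a $\tfrac15$-contractible loop at $p$ of length less than $\ell$ is $\tfrac1{10}$-contractible.}
\end{equation}
If not, apply Lemma \ref{count}(iii) with radius $a=\frac1{40}$ and $h=\frac15$. With \eqref{Wlarge} and the last statement of Lemma \ref{jac}, this gives
$$\tfrac32\,\omega_na^n\leq2W(p,a,\tfrac14)\leq V_0(p,a+\ell)\leq e^{\ep_1}\big(1+\tfrac1{3n}\big)^n\omega_na^n<\tfrac32\,\omega_na^n,$$
a contradiction.

Now consider the paths of length less than $\rho$ which start at $p$. Write $c\sim c'$ if they have the same end point and $c\bar c'$ is $\frac1{10}$-contractible. This relation is reflexive and symmetric. If $c\sim c'\sim c''$, deform $c\bar c''$ to $(c\bar c')(c'\bar c'')$ and contract the two factors in turn. The lengths stay below $\frac1{10}+\ell<\frac15$, so $c\sim c''$ by \eqref{nodeath}. Let $N$ be the set of equivalence classes, $\tilde p$ the class of the constant path, and $\pi$ the end point map.

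As for the universal cover, the basic neighbourhoods of $[c]$ consist of the classes $[cb]$, where $b$ runs through the sufficiently short geodesics starting at the end point of $c$. For $c,c'$ with the same end point and such $b$, we have $cb\sim c'b$ if and only if $c\sim c'$, because $cb\bar b\bar c'$ is $\ell$-homotopic to $c\bar c'$. So small neighbourhoods do not depend on the representative, and distinct points in a fibre of $\pi$ have disjoint neighbourhoods. Hence $N$ is a Hausdorff manifold and $\pi$ is a local diffeomorphism.

Give $N$ the metric $\pi^*g$. Each path $c$ from $p$ of length less than $\rho$ lifts to a path from $\tilde p$ to $[c]$. Thus $N=B_\rho(\tilde p)$, and $\exp_{\tilde p}$ is defined on all vectors of length less than $\rho$. By the Hopf--Rinow argument, smaller closed balls about $\tilde p$ are compact.

If $c\sim c'$, then $c\simeq c\bar c'c'\simeq c'$ is a $\frac14$-homotopy. So $\pi^{-1}(y)$ has at least $\beta(p,y,\rho,\frac14)$ elements, and $\vol N\geq(1-\delta)\omega_n\rho^n$ by \eqref{Wlarge}. The statement on injectivity follows from the definition of $\sim$, since points of $B_s(\tilde p)$ are represented by paths of length less than $s$.
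\end{proof}

We turn to the flow, and write $\Box=\partial_t-\Delta_{g(t)}$. We use two standard distance estimates: see \cite[Lemma 8.3]{Per} and \cite[Corollary 3.3 and Section 7]{ST1}. There is a $C_0=C_0(n,c_0)$ such that, if $|\Rm|\leq c_0/t$ on a relatively compact ball ${}^0B_a(y)$, then $D:=d_t(y,\cdot)+C_0\sqrt t$ satisfies
\begin{equation}\label{dist}
\{D(\cdot,t)<a\}\subseteq{}^0B_a(y),\qquad\Box D\geq0\ \text{ where }D<a\text{ and }d_t(y,\cdot)>\sqrt t .
\end{equation}
The differential inequality holds in the barrier sense.

The next lemma is a local variant of the pseudolocality theorems of Perelman \cite{Per} and Tian--Wang \cite{TW}. Our flows are incomplete, so we give a direct proof.

\begin{lemma}\label{improve}
Let $c_0,\alpha>0$. The following holds for all sufficiently large $L$, depending on $n,c_0,\alpha$. Let $(N^n,g(t))_{t\in[0,1]}$ be a smooth Ricci flow with ${}^0B_L(x)$ relatively compact, and assume
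\begin{itemize}
\item[(i)] $\Ric(g(0))\geq-L^{-3}$ on ${}^0B_L(x)$, and $\vol{}^0B_L(x)\geq(1-L^{-1})\omega_nL^n$;
\item[(ii)] $|\Rm|\leq c_0/t$ on ${}^0B_L(x)\times(0,1]$;
\item[(iii)] $\vol_{g(t)}{}^tB_{\sqrt t}(x)\geq\frac12\omega_nt^{n/2}$ for $t=\frac12$.
\end{itemize}
Then $|\Rm|(x,t)\leq\alpha$ for $t\in[\frac12,1]$, and the inequality in {\rm(iii)} holds for $t=1$.
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $L\to\infty$. We omit the index. The symbol $o(1)$ refers to this sequence, and $C$ depends only on $n$ and $c_0$. Let $\mathbb B_a\subset\R^n$ be the closed ball of radius $a$ about $0$.

By (i), the initial pointed manifolds converge to $\R^n$ in the Gromov--Hausdorff sense \cite{Col,CC2}. On any fixed ball, the Euclidean coordinates are uniform limits of harmonic maps \cite{CC1}. By \cite[Theorem 7.10]{CJN}, these maps are eventually diffeomorphisms onto their images, with Lipschitz constants tending to one. Letting $\varrho\to\infty$ slowly enough, with $10\varrho<L$, we get embeddings $w:{}^0B_{10\varrho}(x)\to\R^n$ with
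$$w(x)=0,\qquad\|dw\|\leq1+o(1),\qquad\big||w|-d_0(x,\cdot)\big|\leq o(1).$$
Here $\|\cdot\|$ is the operator norm. The image of $w$ meets $\mathbb B_{9\varrho}$ in an open and closed subset, and so contains it. Put $\Omega=w^{-1}(\mathbb B_{9\varrho})$ and $U=w^{-1}(\mathbb B_{4\varrho})$. Let $u$ solve $\Box u=0$ on $\Omega\times[0,1]$, with $u=w$ on the parabolic boundary. Then $|u|\leq9\varrho$. We first show that
\begin{equation}\label{three}
R\geq-o(1),\qquad\|du\|\leq1+o(1),\qquad|u-w|\leq C\qquad\text{on }U\times[0,1].
\end{equation}

Fix $y\in U$, so that ${}^0B_{4\varrho}(y)\subset\Omega$, and let $D$ be as in \eqref{dist}. For $i=1,2$, let $\phi_i$ be a non-increasing cut-off function of $D/\varrho$, equal to one for $D\leq i\varrho$ and to zero for $D\geq(i+1)\varrho$. Then $\Box\phi_i\leq C\varrho^{-2}$ and $|\nabla\phi_i|\leq C\varrho^{-1}$.

Since $\Box R\geq\frac2nR^2$, a negative minimum of $\phi_1^2R$ attained at a positive time is at least $-C\varrho^{-2}$, as in \cite{Chen}. Together with (i), this proves the first estimate.

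Let $f=\langle\xi,u\rangle$ for a unit vector $\xi$. From $\Box|\nabla f|^2=-2|\nabla^2f|^2$ we get
\begin{equation}\label{bern}
\Box(\phi_i^2|\nabla f|^2)\leq C\varrho^{-2}|\nabla f|^2 .
\end{equation}
Also $\Box f^2=-2|\nabla f|^2$. The maximum principle for $\phi_2^2|\nabla f|^2+C\varrho^{-2}f^2$ therefore shows $|\nabla f|\leq C$ where $D\leq2\varrho$. Inserting this in \eqref{bern} with $i=1$ gives $|\nabla f|^2(y,t)\leq1+o(1)+C\varrho^{-2}$. This is the second estimate.

Choose a smooth non-decreasing $\Psi$, constant on $[0,C_0+2]$, with $\Psi(s)\geq s$ and $\Psi''\leq1$. On $\{D\leq3\varrho\}$, the function $6(\Psi(D)+t)$ is a supersolution which dominates $f-f(y,0)$ on the parabolic boundary. Evaluating at $y$ gives the third estimate.

Next we show that $u$ almost preserves volume. Let $\hat u=\mu u$, where $\mu=1-o(1)$ is chosen so that $\|d\hat u\|\leq1$ on $U\times[0,1]$. The map $u(\cdot,t)\circ w^{-1}$ moves points of $\mathbb B_{4\varrho}$ by at most $C$. So $|\hat u|>2\varrho$ on $\partial U$, and $\hat u(U,t)\supseteq\mathbb B_{2\varrho}$ by degree theory. The area formula gives, as measures on $\mathbb B_{2\varrho}$,
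\begin{equation}\label{nu}
\nu_t:=\hat u_*(dV_{g(t)}|_U)-dz\ \geq\ \hat u_*\big((1-|\det d\hat u|)\,dV_{g(t)}|_U\big)\ \geq\ 0 .
\end{equation}
The total mass of $\nu_t$ is at most $C\varrho^n$, because $R\geq-o(1)$. All singular values of $d\hat u$ lie between $|\det d\hat u|$ and $1$. Hence $G^{ab}:=\langle\nabla\hat u^a,\nabla\hat u^b\rangle$ satisfies
\begin{equation}\label{G}
|G^{ab}-\delta^{ab}|\leq2(1-|\det d\hat u|).
\end{equation}

Let $F(z)=\eta(|z|/\varrho)\exp(-\sqrt{1+|z|^2})$, where $\eta$ is a cut-off function equal to one on $[0,1]$ and to zero on $[2,\infty)$. Then $|\partial^2F|\leq CF+Ce^{-\varrho}$. Put $E(t)=\int F\,d\nu_t$. Bishop's inequality and the properties of $w$ give $E(0)\leq o(1)$. Since $\Box(F\circ\hat u)=-F_{ab}(\hat u)G^{ab}$, and $F\circ\hat u$ vanishes near $\partial U$,
$$E'(t)=-\int_U\big(F_{ab}(\hat u)G^{ab}+R\,F(\hat u)\big)\,dV_{g(t)} .$$
Now $\int_{\R^n}F_{ab}\delta^{ab}\,dz=0$. So \eqref{three}, \eqref{nu} and \eqref{G} imply
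$$E'\leq C\int|\partial^2F|\,d\nu_t+o(1)(E+C)\leq CE+o(1).$$
It follows that $\sup_{[0,1]}E\to0$.

Finally we pass to a limit. Assumptions (ii) and (iii) bound the injectivity radius at $(x,\frac12)$ from below \cite{CGT}. By \eqref{dist}, every ball ${}^tB_a(x)$ of fixed radius eventually lies in $U$. By Hamilton's compactness theorem \cite{Ham}, a subsequence of the pointed flows converges smoothly to a complete flow on $(0,1]$. By \eqref{three} and parabolic regularity, we may assume that the maps $\hat u$ converge smoothly as well. The limit map has $\|d\hat u\|\leq1$, and it has $|\det d\hat u|=1$ by \eqref{nu} and $E\to0$. At each time it is therefore a local isometry from a complete connected manifold to $\R^n$, and so an isometry. Both conclusions of the lemma then hold far out in the subsequence, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{local}}

We use the following consequence of the work of Hochard and Shi, in the form given in \cite[Proposition 4.2]{LT}.

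\begin{lemma}\label{restart}
There are $a(n)\in(0,1]$ and $\Lambda(n)>1$ with the following property. Let $(N^n,h_0)$ be a possibly incomplete manifold with $|\Rm|\leq\varrho^{-2}$. Then there is a smooth Ricci flow $h(t)$ on $N\times[0,a\varrho^2]$ with $|\Rm|\leq\Lambda\varrho^{-2}$, such that $h(0)=h_0$ at all points whose $h_0$-ball of radius $\varrho$ is relatively compact in $N$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{local}]
We may assume $r=1$ and $\alpha\leq a(n)$. Put $c_0=2\Lambda$, and let $C_0$ be as in \eqref{dist}. Fix $L\geq C_0+2$ for which Lemma \ref{improve} holds, and set $A=\alpha^{-1/2}+C_0+1+2L$. Balls without a time label are taken with respect to $g$.

\smallskip
\noindent{\bf Step 1.} \emph{We unwrap a ball of definite size about each $x\in B_{1-\sigma/2}(p)$.}

Let $\delta=\frac1{4L}$, and let $r_1\leq\sigma/4$ satisfy $r_1^2\leq\ep_1(n,\delta)$. Volume comparison along a chain of balls from $p$ to $x$ gives $\vol B_1(p)\leq C(n,r_1)\vol B_{r_1}(x)$. So $k(x,r_1)\leq\ep_1$, if $\ep$ is small enough in terms of $n$ and $r_1$. Theorem \ref{unwrap} provides a $\delta$-unwrapping $(N_x,\tilde x)$ at $x$ of radius $\rho=r_1/(240n)$. On $N_x$ we have $\Ric\geq-2$. We fix $r_1$ so small that the Bishop--Gromov theorem gives
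\begin{equation}\label{allscales}
\vol B_s(\tilde x)\geq(1-L^{-1})\omega_ns^n\quad\text{for all }s\leq\rho .
\end{equation}
This determines $\ep$. Now choose $T>0$ with
$$2T\leq L^{-3},\qquad L\sqrt T<\rho,\qquad 3A\sqrt T\leq\sigma/2 .$$

For a large integer $m$, put $t_i=2^{i-m}T$, $s_0=1-\sigma/2$ and $s_{i+1}=s_i-A\sqrt{t_i}$. We prove the following statement for $i=0,\dots,m$.
\begin{itemize}
\item[$(P_i)$] There is a Ricci flow on $B_{s_i}(p)\times[0,t_i]$ starting from $g$, with $|\Rm|\leq\alpha/t$. For each $x\in B_{s_{i+1}}(p)$, its pull-back to $N_x$ satisfies $\vol_{g(t_i)}{}^{t_i}B_{\sqrt{t_i}}(\tilde x)\geq\frac12\omega_nt_i^{n/2}$.
\end{itemize}
The last ball lies over $B_{s_i}(p)$, by \eqref{dist}. Lemma \ref{restart}, applied to $B_1(p)$ with a small $\varrho$, gives a flow of bounded curvature on $B_{s_0}(p)$ which starts from $g$. By \eqref{allscales}, $(P_0)$ holds if $m$ is large. The number $m$ depends on $g$, but it does not enter the estimates. Assume now $(P_i)$ for some $i<m$.

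\smallskip
\noindent{\bf Step 2.} \emph{We extend the flow to time $t_{i+1}$, with a worse curvature bound.}

Apply Lemma \ref{restart} to $(B_{s_i}(p),g(t_i))$ with $\varrho=\sqrt{t_i/\alpha}$. The new flow exists for a time $a\varrho^2\geq t_i$. By \eqref{dist}, it starts from $g(t_i)$ on $B_{s'}(p)$, where $s'=s_i-(\alpha^{-1/2}+C_0+1)\sqrt{t_i}$. Joining the two flows gives a smooth flow on $B_{s'}(p)\times[0,t_{i+1}]$. It satisfies $|\Rm|\leq c_0/t$, since $\Lambda\alpha/t_i\leq2\Lambda/t$ for $t\leq2t_i$.

\smallskip
\noindent{\bf Step 3.} \emph{We recover the original bounds away from the boundary.}

Let $x\in B_{s_{i+1}}(p)$. The ball $B_{L\sqrt{t_{i+1}}}(\tilde x)$ has compact closure in $N_x$, and this closure lies over $B_{s'}(p)$. Pull the flow back to a neighbourhood of it, and rescale so that $t_{i+1}$ becomes $1$. Hypothesis (i) of Lemma \ref{improve} follows from \eqref{allscales} and $2T\leq L^{-3}$. Hypothesis (ii) follows from Step 2, and (iii) from $(P_i)$. Scaling back, we get
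$$|\Rm|(x,t)\leq\alpha/t_{i+1}\leq\alpha/t\quad\text{for }t\in[t_i,t_{i+1}],$$
together with the volume bound at $(\tilde x,t_{i+1})$. This proves $(P_{i+1})$.

Since $t_m=T$ and $s_m\geq s_0-3A\sqrt T\geq1-\sigma$, the theorem follows from $(P_m)$.
\end{proof}

\section{Proof of Theorem \ref{gap}}

Fix $p\in M$ and radii $r_j\to\infty$ with $k(p,r_j)\to k_\infty$.

\begin{proof}[Proof of {\rm(a)}]
Theorem \ref{unwrap} gives $\delta_j$-unwrappings at $p$, with $\delta_j\to0$ and radii tending to infinity. Let $s$ be less than the injectivity radius at $p$. Then $B_s(\tilde p)$ is mapped isometrically onto $B_s(p)$. The Bishop--Gromov theorem on the unwrapping gives $\vol B_s(p)\geq(1-\delta_j)\omega_ns^n$. Letting $j\to\infty$, we obtain equality in Bishop's inequality. So $B_s(p)$ is flat. Since $p$ was arbitrary, $g$ is flat.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
We first reduce to the simply connected case. Let $\widetilde B_r\subset\widetilde M$ be the ball about a lift of $p$, and let $m_r(y)$ be the number of lifts of $y$ in $\widetilde B_r$. For $y,y'\in B_r(p)$, lifting a shortest path from $y$ to $y'$ shows that $m_r(y)\leq m_{3r}(y')$. Multiply by $R(y)\geq0$ and integrate over $y$ and $y'$:
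$$\vol B_r(p)\int_{\widetilde B_r}R\leq\vol\widetilde B_{3r}\int_{B_r(p)}R\leq3^n\vol\widetilde B_r\int_{B_r(p)}R .$$
Thus $k_\infty(\widetilde M)\leq3^nk_\infty(M)$, and we may assume $M=\widetilde M$. By enlarging $C(n)$, we may also assume $k_\infty<\ep_1(n,\frac14)$. Write $\theta=\AVR(M)$.

Next we show $\theta\geq\frac34$. Fix $s>0$. By compactness, the loops at $p$ of length less than $2s$ lie in finitely many $(2s+1)$-homotopy classes. As $M$ is simply connected, they are all $\frac{r_j}{10}$-contractible for large $j$. The $\frac14$-unwrapping which Theorem \ref{unwrap} gives at scale $r_j$ is then injective on $B_s(\tilde p)$. So $\vol B_s(p)\geq\frac34\omega_ns^n$ by the Bishop--Gromov theorem. Hence $\theta\geq\frac34$, and $\vol B_r(x)\geq\frac34\omega_nr^n$ for all $x$ and $r$.

It follows that every loop of length less than $\ell$, based at any point $x$, is $(6n+1)\ell$-contractible. Indeed, such a loop is $h$-contractible for some $h$. If the claim failed, then Lemma \ref{count}(i) and (iii), with $r=3n\ell$, would give
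$$\tfrac32\omega_nr^n\leq2\vol B_r(x)\leq V_0(x,r+\ell)\leq\big(1+\tfrac1{3n}\big)^n\omega_nr^n<\tfrac32\omega_nr^n.$$
Consequently any two paths $c,c'$ of length less than $r$ with the same end points are $13nr$-homotopic, by way of $c\bar c'c'$. That is,
$$W(x,r,13nr)=\vol B_r(x)\quad\text{for all }x\text{ and }r.$$
Put $\rho_j=r_j/(26n)$. Lemma \ref{average}, with $r=\rho_j$, $s=\rho_j/2$ and $h=r_j/2$, now gives points $x_j\in B_{\rho_j/2}(p)$ with
\begin{equation}\label{lower}
\vol B_{\rho_j}(x_j)\geq\big(1-C(n)k(p,r_j)\big)\omega_n\rho_j^n .
\end{equation}

By the theorems of Cheeger and Colding \cite{CC1,CC2}, a subsequence of $(M,\rho_j^{-2}g,p)$ converges to a metric cone $C(Z)$ with vertex $o$, and the volumes of balls converge. In particular $\vol B_{1/2}(o)=2^{-n}\theta\omega_n$. We may assume that $x_j$ converges to a point $x$ with $d(o,x)\leq\frac12$.

The volume measure of the cone is $s^{n-1}ds\,d\mathcal H^{n-1}_Z$, and $Z$ is a non-collapsed $\mathrm{RCD}(n-2,n-1)$ space \cite{Ket,DG}. So a ball in $Z$ has at most the volume of a ball of the same radius in the unit sphere $S^{n-1}$. The ball $B_1(x)$ meets each cross-section in a ball of $Z$, whose radius is given by the same formula as in $\R^n$. Therefore
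$$\vol\big(B_1(x)\setminus B_{1/2}(o)\big)\leq(1-2^{-n})\omega_n.$$
Together with \eqref{lower}, this gives
$$1-C(n)k_\infty\leq\omega_n^{-1}\vol B_1(x)\leq1-2^{-n}(1-\theta),$$
which is (b).
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
A complete manifold with $\Ric\geq0$ and $\AVR$ sufficiently close to one is diffeomorphic to $\R^n$ \cite[Theorem A.1.11]{CC2}. So the first claim follows from (b).

For small $\ep$ and large $j$, Theorem \ref{local} with $\sigma=\frac12$ gives flows on $B_{r_j/2}(p)\times[0,Tr_j^2]$ which start from $g$ and satisfy $|\Rm|\leq\alpha/t$. We pass to a limit in the usual way, as in \cite{ST2,LT}. By Chen's local estimate \cite[Corollary 3.2]{Chen} and Shi's estimates, the curvatures and their derivatives are bounded on each compact subset of $M\times[0,\infty)$, independently of $j$. A subsequence therefore converges smoothly to a flow on $M\times[0,\infty)$ with $g(0)=g$ and $|\Rm|\leq\alpha/t$. By \eqref{dist}, each ball at time $t$ lies in a ball at time zero. So the flow is complete.
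\end{proof}

\appendix
\section{The Jacobian as a product over eigenvalues}

The following formula of Gelfand--Yaglom type is classical; see for example \cite{LS}. We include a proof because Lemma \ref{jac} depends on it.

\begin{lemma}\label{product}
Let $K(t)$, $t\in[0,1]$, be a continuous family of real symmetric $d\times d$ matrices. Let $Y''+KY=0$, $Y(0)=0$, $Y'(0)=I$. Let $\lambda_i$ be the non-zero eigenvalues, with multiplicity, of $\int\langle KX,X\rangle$ with respect to $\int|X'|^2$ on $H^1_0([0,1],\R^d)$. Then $\sum|\lambda_i|<\infty$, and
$$\det Y(1)=\prod_i(1-\lambda_i),\qquad\sum_i\lambda_i=\int_0^1t(1-t)\tr K(t)\,dt .$$
\end{lemma}

\begin{proof}
For $z\in\mathbb C$, let $Y_z$ solve the same problem with $zK$ in place of $K$. The function $P(z)=\det Y_z(1)$ is entire, with $P(0)=1$ and $|P(z)|\leq Ce^{C\sqrt{|z|}}$. It vanishes exactly when $X''+zKX=0$ has a non-zero solution with $X(0)=X(1)=0$, that is, at the real numbers $1/\lambda_i$. The multiplicity of the eigenvalue $1/z$ is the dimension of $E:=\ker Y_z(1)$.

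We check that this is also the order of the zero. The matrix $Y_z^TY_z'$ is symmetric, so $Y_z'(1)$ maps $E$ isomorphically onto the orthogonal complement of the image of $Y_z(1)$. For $\xi\in E$, differentiate the equation in $z$ and integrate by parts:
$$\langle\partial_zY_z(1)\xi,Y_z'(1)\xi\rangle=\int_0^1\langle KY_z\xi,Y_z\xi\rangle\,dt=\frac1z\int_0^1|Y_z'\xi|^2\,dt .$$
This is non-zero for $\xi\neq0$. Hence $\partial_zY_z(1)$ maps the kernel of $Y_z(1)$ isomorphically onto its cokernel, and $P$ vanishes to order exactly $\dim E$.

Hadamard's factorisation theorem now gives $\sum|\lambda_i|<\infty$ and $P(z)=\prod(1-z\lambda_i)$. Setting $z=1$ proves the first formula. The second follows by computing $P'(0)$, since $Y_0(t)=tI$ and $\partial_zY_z(1)|_{z=0}=-\int_0^1t(1-t)K\,dt$.
\end{proof}

\end{document}
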